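\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{{\mathbb D}}
\def\Pd{{\mathcal P}_d}
\def\Hb{\overline H}
\def\Db{\overline{\mathbb D}}
\def\ii{{\rm i}}
\def\dd{{\rm d}}
\def\OO{{\mathcal O}}
\def\ssm{\smallsetminus}
\def\eps{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\res}{res}

\title{Closures of Hyperbolic Components of Disjoint Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which hyperbolic components of disjoint type, in the space of monic centered polynomials of degree $d$, have a closed ball as closure. This is the case if and only if no repelling cycle is a rotation cycle on the boundaries of the immediate basins of three attracting cycles. Otherwise the component bumps into itself and its closure is not a manifold. In particular, the closure is always a ball when $d=3$, and there are counterexamples for every $d\geq 4$.
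\end{abstract}

\maketitle

\section*{Introduction}

Let $\Pd\simeq\C^n$, with $n:=d-1$, be the space of monic centered polynomials of degree $d\geq 2$. A hyperbolic component $H\subset\Pd$ is of {\em disjoint type} if each $g\in H$ has $n$ attracting cycles $C_1,\ldots,C_n$ in $\C$. Such a component is bounded, and the multipliers of the cycles define a biholomorphism
\[\lambda=(\lambda_1,\ldots,\lambda_n):H\to\D^n\]
(see \cite{M1}). For $d=2$ these are the hyperbolic components of the Mandelbrot set, and Douady and Hubbard \cite{DH} proved that $\lambda$ extends to a homeomorphism $\Hb\to\Db$.

The problem of describing boundaries of hyperbolic components in higher degree was put forward by Milnor \cite{M2}, who showed that they are semi-algebraic in the disjoint case. Cao, Wang and Yin \cite{CWY} proved that capture components, in families defined by periodic critical relations, are bounded by spheres. Luo \cite{Lu} proved that for $d\geq 4$, the component containing $z^d$ bumps into itself. Gao, Wang and Wang \cite{GWW} showed that the bounded components which are not of disjoint type have boundaries of full Hausdorff dimension. For rational maps, Dudko and Luo \cite{DL} studied the closures of components of disjoint type whose Julia sets are Sierpi\'nski carpets, so that the basins do not touch.

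These results leave open whether the closure of a component of disjoint type is a ball. The difficulty is that several attracting cycles may merge into one parabolic cycle, and the limit map is then not determined by the multipliers. We settle the question in every degree.

Let $p_i$ be the period of $C_i$ and let $U_i$ be the component of its immediate basin which contains a critical point. The return map $g^{p_i}$ on the Jordan curve $\partial U_i$ is conjugate to angle doubling. So, for each root of unity $\omega={\rm e}^{2\pi\ii r}$, it has exactly one cycle which it permutes like the rotation of angle $r$ (see \cite{BS}). We denote by $R_i(\omega)$ the corresponding repelling cycle of $g$, and call it a {\em rotation cycle} of $C_i$. The {\em valence} $v(H)$ is the largest number of attracting cycles having a common rotation cycle. It does not depend on $g\in H$.

We say that $H$ {\em self-bumps} if there is a point $f\in\partial H$ such that $H\cap W$ is disconnected for all sufficiently small neighborhoods $W$ of $f$.

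\begin{theorem}\label{theo:main}
Let $H\subset\Pd$ be a hyperbolic component of disjoint type. Then $\lambda$ extends to a continuous map $\Hb\to\Db^n$.
\begin{enumerate}
\item If $v(H)=1$, the extension is a homeomorphism.
\item If $v(H)=2$, the extension is not injective, but $\Hb$ is homeomorphic to a closed ball of dimension $2n$, with $\partial H$ as its boundary sphere.
\item If $v(H)\geq3$, then $H$ self-bumps and $\Hb$ is not a topological manifold with boundary.
\end{enumerate}
\end{theorem}

We always have $v(H)\leq d-1$. Equality holds for the component containing $z^d+\frac{d}{d-1}z$: all critical points of this map are fixed, and $0$ is its only repelling fixed point, so that $R_i(1)=\{0\}$ for all $i$.

\begin{corollary}
The closures of all hyperbolic components of disjoint type in $\Pd$ are closed balls if and only if $d\leq3$.
\end{corollary}

The proof requires local coordinates at every point of $\partial H$. They are provided by a transversality principle due to Epstein \cite{E1,E2}, based on the push-forward of quadratic differentials; see also Levin \cite{Le}. Banerjee, Buff, Canela and Epstein \cite{BBCE} carried it out for a triple fixed point, by expressing the derivatives of the coefficients of a Weierstrass polynomial as residues. We use the same device in \S\ref{sec:split} and \S\ref{sec:trans}, where we prove the version we need. In \S\ref{sec:clusters}, we describe how cycles merge at the boundary. In \S\ref{sec:pinch}, we show that they can only merge at a common rotation cycle. In \S\ref{sec:mult}, we extend $\lambda$ to $\Hb$. In \S\ref{sec:ball}, we identify $\Hb$ with an explicit blow-up of $\Db^n$ when $v(H)\leq2$. In \S\ref{sec:bump}, we produce self-bumps when $v(H)\geq 3$.

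The classical facts which we use are listed in Appendix \ref{sec:app}.

\section*{Notation}

We write $g^m$ for the $m$-th iterate of $g$. A cycle is {\em parabolic} if its multiplier is a root of unity. The component $H$ is fixed throughout. Since it is simply connected and its maps have no indifferent cycles, each cycle can be followed over $H$, and we keep the same name for it. We denote by $z_i$ the point of $C_i$ in $U_i$ and by $c_i$ the critical point in $U_i$.

If $q=Q(z)\,\dd z^2$ is a quadratic differential, $|q|$ is the measure with density $|Q|$. The push-forward $f_*q$ by a polynomial $f$ is the sum of the pullbacks of $q$ by the inverse branches of $f$. The triangle inequality gives $\int_Y|f_*q|\leq\int_{f^{-1}(Y)}|q|$.

\section{Splitting parabolic cycles\label{sec:split}}

Let $x$ be a periodic point of $f\in\Pd$, of period $p$, whose multiplier $\omega$ is a primitive $k$-th root of unity. Then $f^{pk}(z)-z$ vanishes at $x$ with order $N+1$, where $N=\nu k$ for some integer $\nu\geq1$. Let $g$ be any holomorphic map close to $f$ on a fixed neighborhood of the cycle, and set
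\[G:=g^p\quad\text{and}\quad F:=G^k.\]
In this section, the fixed points of $F$ are the $N+1$ fixed points close to $x$, counted with multiplicity. The cycles of $g$ through those points are the {\em nearby cycles}. All iterates of $f^{pk}$ have a fixed point of the same multiplicity at $x$. So, a cycle of bounded period which tends to the cycle of $x$ as $g\to f$ is eventually a nearby cycle.

\subsection{The polynomial of nearby cycles}

If $k=1$, let $\zeta$ be $z$ minus the barycenter of the fixed points of $F$. If $k>1$, set
\[\zeta:=\frac1k\sum_{j=0}^{k-1}\omega^{-j}G^j,\quad\text{so that}\quad\zeta\circ G=\omega\zeta+\frac\omega k(F-z).\]
In both cases, $\zeta$ is a coordinate near $x$ which depends holomorphically on $g$, and vanishes at $x$ when $g=f$. The Weierstrass Preparation Theorem gives
\begin{equation}\label{eq:prep}
F-z=u_g\cdot P_g(\zeta),
\end{equation}
where $u_g$ does not vanish and $P_g$ is monic of degree $N+1$. We multiply $\zeta$ by a constant so that $u_g(x)\zeta'(x)=1$ when $g=f$.

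If $k=1$, we set $\Pi_g:=P_g$; its roots have sum $0$. If $k>1$, then $G$ acts on the fixed points of $F$ by $\zeta\mapsto\omega\zeta$, preserving multiplicities. We may thus write
\[P_g(\zeta)=\zeta^{1-k}\,\Pi_g(\zeta^k)\quad\text{with}\quad\Pi_g(0)=0.\]
In both cases, $\Pi_g$ is monic of degree $\nu+1$ and its distinct roots correspond to the nearby cycles. It has $\nu$ free coefficients $a_1,\ldots,a_\nu$. These are holomorphic functions of $g$, which vanish simultaneously if and only if there is a single nearby cycle.

\subsection{Residues}

We shall use the following $1$-form, due to Buff:
\[\alpha_g:=\frac{(F'-1)\,\dd z}{(F-z)\log F'}=h_g(\zeta)\frac{\dd\zeta}{P_g(\zeta)}.\]
Here $\log 1=0$, the function $h_g$ is holomorphic and $h_f(0)=1$. The residue at a simple fixed point $z$ is $1/\log F'(z)$. Integrating on a fixed small circle around $x$, we define a holomorphic function
\[T(g):=-\frac1{2\pi\ii k}\oint\alpha_g.\]
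If $C$ is a nearby cycle corresponding to a simple root $w$ of $\Pi_g$, we denote its contribution to $T(g)$ by $\tau(C)$. If $\ell$ is the multiplier of $C$, then $\tau(C)=-1/(k\log\ell^k)$ when $C$ has period $p$, and $\tau(C)=-1/\log\ell$ when it has period $pk$. Thus, $C$ is attracting if and only if $\re\tau(C)>0$. In both cases,
\begin{equation}\label{eq:tau}
\tau(C)=-\frac{1+o(1)}{k\,\Pi_g'(w)}\quad\text{as }g\to f.
\end{equation}
When all roots are simple, $T(g)=\sum\tau(C)$. By continuity, $T$ is invariant under changes of coordinates and does not depend on the point $x$ of the cycle.

The next lemma says that a parabolic cycle cannot split with bounded residues.

\begin{lemma}\label{lem:gap}
Let $M>0$. If $g$ is close enough to $f$ and all residues of $\alpha_g$ have modulus at most $M$, then $g$ has a single nearby cycle.
\end{lemma}

\begin{proof}
Otherwise, there is a sequence $g_m\to f$ with bounded residues such that the largest modulus $r_m$ of a root of $P_{g_m}$ is positive. Along a subsequence, in the coordinate $\zeta/r_m$, the forms $r_m^N\alpha_{g_m}$ tend to $\dd\zeta/P$, where $P$ is monic and centered, has degree $N+1$ and has a root of modulus $1$. In particular, $P$ has at least two distinct roots. All residues of $\dd\zeta/P$ vanish. So, this form has a rational primitive, whose degree is at most $N-1$, as one sees by counting poles. But the primitive has local degree $N$ at infinity, a contradiction.
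\end{proof}

\section{Transversality\label{sec:trans}}

Fix $f\in\Hb$. A parabolic cycle of $f$ is {\em closed} if $\re T(f)\geq0$, and {\em open} otherwise. To each non-repelling cycle of $f$ in $\C$, we attach the following functions of $g$:
\begin{itemize}
\item the multiplier, if the cycle is not parabolic;
\item $a_1,\ldots,a_\nu$, if it is parabolic and open;
\item $a_1,\ldots,a_\nu$ and $T$, if it is parabolic and closed.
\end{itemize}
The number of those functions is the {\em weight} of the cycle.

\begin{proposition}\label{prop:trans}
The derivatives at $f$ of the functions attached to any finite set of non-repelling cycles are linearly independent on the tangent space of $\Pd$. In particular, the weights have sum at most $n$.
\end{proposition}

The rest of this section is devoted to the proof.

\subsection{Local perturbations}

We first regard the derivatives as linear forms on the space of all holomorphic germs $\dot f$ along the cycles.

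\begin{lemma}\label{lem:germs}
These forms are linearly independent. The derivative of a multiplier, of $a_j$ and of $T$ only depend on the jets of $\dot f$ of order $1$, $N-1$ and $2N+1$ respectively. All of them vanish on $f'\vartheta-\vartheta\circ f$, for any holomorphic germ $\vartheta$ along the cycles.
\end{lemma}

\begin{proof}
The last assertion holds because the functions do not change when $f$ is conjugated by $z+t\vartheta(z)$. For the others, we may treat one cycle at a time.

A multiplier only depends on $1$-jets to first order. A cycle of $f$ contains at most one critical point, since an attracting cycle persists for close maps of $H$. Choose a point $x$ of the cycle, critical if possible. Taking $\dot f=z-x$ near $x$ and $\dot f=0$ near the other points changes the multiplier to first order.

For a parabolic cycle, \eqref{eq:prep} gives $\dot F=u_f\dot P(\zeta)+\OO(\zeta^N)$. So, $\dot P$ is determined by the $(N-1)$-jet of $\dot F$. It is a combination of the $\nu$ monomials $\zeta^e$ with $0\leq e<N$ and $e\equiv1\bmod k$. If $F-z\sim b(z-x)^{N+1}$ and $\dot F=c(z-x)^{2N+1}+\cdots$, then $\dot P=0$, and differentiating $\alpha_g$ gives $\dot T=c/(kb^2)$. This proves the statements about jets. Finally, for $e\equiv1\bmod k$, precomposing $f$ near $x$ with $z+t(z-x)^e$ yields $\dot F\sim k(z-x)^e$. On those perturbations, the forms have a triangular matrix with non-zero diagonal.
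\end{proof}

\subsection{An invariant quadratic differential}

Assume that a non-trivial linear combination $L$ of the forms vanishes on the tangent space of $\Pd$, that is, on the polynomials of degree at most $d-2$. By Lemma \ref{lem:germs},
\[L(\dot f)=\sum_x\res_x(\Theta\dot f\,\dd z)\]
for a rational function $\Theta\neq0$ which vanishes at infinity and has its poles on the cycles. The assumption means that $\Theta=\OO(z^{-d})$ at infinity. Set
\[Q:=f'\Theta\quad\text{and}\quad Q_1(w):=\sum_{f(z)=w}\frac{\Theta(z)}{f'(z)}.\]
Both functions are rational and vanish at infinity. Since $Q_1\,\dd w$ is the trace of the $1$-form $\Theta\,\dd z$, the poles of $Q_1$ lie on the cycles. For any germ $\vartheta$,
\[0=L(f'\vartheta-\vartheta\circ f)=\sum_x\res_x\bigl((Q-Q_1)\vartheta\,\dd z\bigr).\]
So, $Q-Q_1$ has no pole, and $Q=Q_1$. In other words, $q:=Q\,\dd z^2$ satisfies
\[q\neq0\quad\text{and}\quad f_*q=q.\]

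\subsection{The balance of mass}

Let $\tilde f$ be an iterate of $f$ which fixes every point of the cycles, with multiplier $1$ at the parabolic ones. For each such point $x$, let $D_x$ be the disk of radius $r$ centered at $x$. Set $D'_x:=D_x$ if $x$ is attracting; otherwise, let $D'_x$ be the component of $\tilde f^{-1}(D_x)$ containing $x$. For small $r$, we have $\tilde f(D'_x)\subset D_x$. Set
\[E_x(r):=\int_{D_x\ssm D'_x}|q|-\int_{D'_x\ssm D_x}|q|.\]

\begin{lemma}\label{lem:flux}
We have $\limsup_{r\to0}E_x(r)\leq0$.
\end{lemma}

\begin{proof}
We may assume that $x=0$ is indifferent. If it is not parabolic, $Q$ has at worst a double pole, and both integrals are taken within distance $\OO(r^2)$ of the circle $|z|=r$. So, $E_x(r)=\OO(r)$.

Assume $x$ is parabolic and write $\tilde f=F^m$ with $F=f^{pk}$. Set $\alpha:=\alpha_f$ and $y:=F-z$. The vector field dual to $\alpha$ is $y-\frac12yy'+\OO(z^{3N+1})$, so its time one map is $F+\OO(z^{3N+1})$. Hence, $\tilde f$ agrees with the time $m$ map up to $\OO(z^{2N+2})$, and
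\[\tilde f^*\alpha=\bigl(1+\OO(z^{2N+1})\bigr)\alpha.\]
By Lemma \ref{lem:germs}, $q=\beta\alpha^2$ with $\beta$ holomorphic, and $\beta(0)=0$ if the cycle is open. The other preimages of $x$ by $\tilde f$ are not poles of $q$, so they contribute at worst a simple pole to $\tilde f_*q=q$. Thus, $\tilde f^*q-q$ has at worst a simple pole at $0$, which means that $\beta\circ\tilde f-\beta=\OO(z^{2N+1})$. If $\beta-\beta(0)$ has order $j$, then $\beta\circ\tilde f-\beta$ has order $j+N$. Therefore $j\geq N+1$, and
\[q=\beta(0)\alpha^2+\OO(z^{-N-1})\,\dd z^2.\]
The integrals are taken within distance $\OO(r^{N+1})$ of the circle $|z|=r$, so the error term contributes $\OO(r)$. Replacing $\tilde f$ by the time $m$ map modifies $D'_x$ by a set of area $\OO(r^{2N+3})$, which contributes $\OO(r)$ as well. The flow preserves the measure $|\alpha^2|$, and its outward flux through $\partial D_x$ is $\im\oint\alpha=-2\pi k\re T(f)$. So,
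\[E_x(r)=-2\pi mk\,|\beta(0)|\re T(f)+\OO(r).\]
Either $\beta(0)=0$ or $\re T(f)\geq0$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trans}]
Let $B$ be a large disk, so that $\tilde f^{-1}(B)$ is compactly contained in $B$. The preimage of $B\ssm\bigcup D_x$ is contained in $\tilde f^{-1}(B)\ssm\bigcup D'_x$. Since $\tilde f_*q=q$, we get
\[0<\int_{B\ssm\tilde f^{-1}(B)}|q|\leq\sum_xE_x(r).\]
This contradicts Lemma \ref{lem:flux}.
\end{proof}

\section{Clusters\label{sec:clusters}}

To keep track of the attracting cycles, we embed $H$ in $\Hb\times\C^n$ by $g\mapsto(g,z_1,\ldots,z_n)$. Let $X$ be the closure of the image and let $\pi:X\to\Hb$ be the projection. The space $X$ is compact, and $\lambda$ extends continuously to it.

Let $\xi=(f,z_1,\ldots,z_n)\in X$. Each $z_i$ lies on a non-repelling cycle of $f$. The {\em cluster} of such a cycle is the set of indices $i$ for which it contains $z_i$. A cluster is parabolic, open or closed if its cycle is.

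\begin{lemma}\label{lem:count}
The cardinality of each cluster is the weight of its cycle. The functions attached to all non-repelling cycles of $f$ form a system of local coordinates $\Phi$ on $\Pd$ near $f$.
\end{lemma}

\begin{proof}
Let $g\in H$ tend to $\xi$. A non-parabolic cycle is the limit of at most one cycle $C_i$. A parabolic cycle has $\nu+1$ nearby cycles, and if all of them are attracting, then $\re T(f)=\lim\sum\re\tau(C)\geq0$. So, the cardinality of a cluster is at most the weight. The cardinalities have sum $n$, and we conclude with Proposition \ref{prop:trans}.
\end{proof}

Thus, for $g\in H$ close to $\xi$, the nearby cycles of a parabolic cycle are the cycles $C_i$ of its cluster, together with exactly one repelling cycle if the cluster is open.

Let $J(\xi)$ be the set of indices $i$ such that $\lambda_i(\xi)$ is a root of unity $\mu_i$. This is the union of the parabolic clusters. If $\mu_i$ has order $k_i$ and $\lambda_i$ is close to $\mu_i$, we use the coordinate $\tau_i$, close to infinity, defined by
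\begin{equation}\label{eq:taui}
\lambda_i=\mu_i\exp\Bigl(-\frac1{k_i^2\tau_i}\Bigr).
\end{equation}
Then $\re\tau_i>0$ in $H$. With the notation of \S\ref{sec:split}, we have $p_ik_i=pk$ and $\tau_i=\tau(C_i)$. For $I\subset J(\xi)$, set $\tau_I:=\sum_{i\in I}\tau_i$. If $I$ is a parabolic cluster, $\tau_I(g)$ has a limit as $g\to\xi$, namely
\[\tau_I(\xi):=\begin{cases}T(f)&\text{if $I$ is closed,}\\ \infty&\text{if $I$ is open.}\end{cases}\]
Indeed, in the open case, $\tau_I=T-\tau(R)$ for the repelling nearby cycle $R$, and $\tau(R)\to\infty$.

\begin{lemma}\label{lem:unique}
Let $Y\subset X$ be connected and non-empty. Assume all points of $Y$ have the same multipliers, the same clusters, and the same value of $\tau_I$ for each parabolic cluster $I$. Then $Y$ is a point.
\end{lemma}

\begin{proof}
Let $\xi\in Y$ and let $\xi'\in Y$ be close to $\xi$. Each parabolic cluster has the same cardinality and type for both points. So, its cycle at $\xi'$ is a limit of $\nu+1$ cycles, as at $\xi$, and all roots of $\Pi_{\pi(\xi')}$ coincide. It follows that $\Phi$ takes the same value at $\pi(\xi)$ and $\pi(\xi')$. These maps are therefore equal, and $\xi'=\xi$ because periodic points of a given period are isolated. Hence $Y$ is discrete.
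\end{proof}

\section{Pinching\label{sec:pinch}}

\subsection{Horocyclic limits}

The arcs constructed below are the usual pinching arcs (compare \cite{Ha}). Fix an index $i$ and a root of unity $\mu_i$ of order $k_i$. Assume that $g\in H$ satisfies \eqref{eq:taui} with $\re\tau_i>1$. Set $G:=g^{p_i}$ and $F:=G^{k_i}$.

Let $\phi:U_i\to\C$ be the linearizing map of $G$, with $\phi(c_i)=1$. It is a branched covering with critical values $\lambda_i^{-j}$, $j\geq0$. Its inverse branch sending $0$ to $z_i$ is defined on $\D$ and tends to $c_i$ at $1$. So,
\[\psi(Z):=\phi^{-1}\bigl({\rm e}^{-Z/(k_i\tau_i)}\bigr)\]
is defined for $\re(Z/\tau_i)>0$, and continues analytically to the complement of the slits $(-\infty,0]+2\pi\ii\tau_i\Z$. There, it satisfies
\[|\psi|\leq2\quad\text{and}\quad F\circ\psi(Z)=\psi(Z+1).\]

\begin{lemma}\label{lem:arc}
The distance from $z_i$ to $R_i(\mu_i)$ tends to $0$ as $\re\tau_i\to+\infty$, uniformly with respect to the other multipliers.
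\end{lemma}

\begin{proof}
Let $\Gamma$ be the image by $\psi$ of the line $\im Z=\pi\re\tau_i$. It is a simple arc which $\phi$ maps to a logarithmic spiral or a ray, and one of its ends is $z_i$. At the other end $|\phi|\to\infty$, so $\Gamma$ accumulates on $\partial U_i$. The segments $\psi([Z,Z+1])$ of $\Gamma$ have bounded hyperbolic length in $U_i$, so their diameters tend to $0$ there. The accumulation set is connected and consists of fixed points of $F$. It is therefore a single point.

The arcs $G^j(\Gamma)$, $0\leq j<k_i$, are disjoint since their images by $\phi$ are, and $G$ permutes them like the rotation by $\mu_i$. Their endpoints on $\partial U_i$ are distinct. Otherwise, an iterate of $G$ would permute non-trivially the arcs landing at one point, whereas it preserves their linear order. So, $\Gamma$ joins $z_i$ to a point of $R_i(\mu_i)$.

By the Cauchy estimate, $|\psi'|\leq1/\re\tau_i$ on the line. Hence $|F(z)-z|\leq1/\re\tau_i$ on $\Gamma$, and the diameter of $\Gamma$ tends to $0$ by Lemma \ref{lem:lemniscate}.
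\end{proof}

Assume now that each coordinate of $\mu\in\Db^n$ is either $0$ or a root of unity. For $r>1$, consider the connected set
\[A_r(\mu):=\bigl\{g\in H~;~\re\tau_i>r\text{ if }\mu_i\neq0,\ \ |\lambda_i|<{\rm e}^{-r}\text{ if }\mu_i=0\bigr\}.\]

\begin{lemma}\label{lem:horo}
As $r\to+\infty$, the sets $A_r(\mu)$ shrink to a point $\xi_\mu\in X$. Its parabolic clusters are open. Two indices $i,j\in J(\xi_\mu)$ belong to the same cluster if and only if $R_i(\mu_i)=R_j(\mu_j)$, and this cycle is the repelling nearby cycle.
\end{lemma}

\begin{proof}
The intersection of the closures of the sets $A_r(\mu)$ in $X$ is connected. Near a parabolic cycle, there is at most one repelling nearby cycle. So, by Lemma \ref{lem:arc}, each point of the intersection has the stated clusters. Lemma \ref{lem:unique} applies.
\end{proof}

\subsection{Sliding along the boundary}

A general point $\xi\in X$ need not be a horocyclic limit. We shall join it to one without breaking its clusters. Set $J:=J(\xi)$. Define $\mu=\mu(\xi)$ by $\mu_i:=\lambda_i(\xi)$ for $i\in J$ and $\mu_i:=0$ otherwise. For $g\in H$ close to $\xi$ and $t\geq0$, let $g^{[t]}\in H$ be given by
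\[\tau_i(g^{[t]})=\tau_i(g)+t\ \text{ if }i\in J\quad\text{and}\quad\lambda_i(g^{[t]})={\rm e}^{-t}\lambda_i(g)\ \text{ if }i\notin J.\]

\begin{proposition}\label{prop:slide}
Let $g_m\in H$ tend to $\xi$. Along a subsequence, the curves $t\mapsto g_m^{[t]}$ converge locally uniformly to a curve $t\mapsto\xi^t$ in $X$. All points $\xi^t$ have the same clusters as $\xi$, and $\tau_I(\xi^t)=\tau_I(\xi)+|I|t$ for each parabolic cluster $I$. Moreover, $\xi^t\to\xi_\mu$ as $t\to+\infty$.
\end{proposition}

\begin{proof}
We may assume that for every $I\subset J$, the sequence $\tau_I(g_m)$ has a limit $\sigma_I\in\C\cup\{\infty\}$. Let $\mathcal L\subset[0,+\infty)\times X$ be the set of accumulation points of all sequences $(t_m,g_m^{[t_m]})$. We claim that the clusters are locally constant on $\mathcal L$.

Let $(t,\eta)\in\mathcal L$ and let $(t',\eta')\in\mathcal L$ be close to it, with $f':=\pi(\eta')$. Indices in distinct clusters of $\eta$ are in distinct clusters of $\eta'$. Let $I\subset J$ be a parabolic cluster of $\eta$, and consider the form $\alpha_{f'}$ near the corresponding cycle. For the maps $g_m^{[t_m]}$ tending to $\eta'$, at most one nearby cycle is repelling. So, with at most one exception, each nearby cycle of $f'$ is a limit of attracting cycles only, say the cycles $C_i$ with $i\in I'\subset I$. Its contribution to $T(f')$ is then $\sigma_{I'}+|I'|t'$, and in particular $\sigma_{I'}$ is finite. There are finitely many sets $I'$, so these contributions are bounded independently of $(t',\eta')$. The total $T(f')$ is bounded, hence so is the exceptional contribution. By Lemma \ref{lem:gap}, $f'$ has a single nearby cycle if $\eta'$ is close enough to $\eta$. This proves the claim.

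If $(t,\eta)\in\mathcal L$ and $I$ is a parabolic cluster of $\eta$, then $\tau_I(\eta)=\sigma_I+|I|t$. By the claim and Lemma \ref{lem:unique}, a connected subset of $\mathcal L$ on which $t$ is constant is a point. This implies that the curves are equicontinuous on bounded intervals. Otherwise, they would have diameters bounded from below on intervals shrinking to a point, and a Hausdorff limit would be a non-trivial connected subset of that kind.

The Arzel\`a--Ascoli Theorem provides the curve $\xi^t$, and the claim shows that the clusters are constant along it. Finally, $\xi^t$ is in the closure of $A_t(\mu)$ for $t>1$.
\end{proof}

\begin{corollary}\label{coro:collide}
Let $I$ be a parabolic cluster of $\xi\in X$. The cycle $R_i(\mu_i)$ is the same for all $i\in I$. If $I$ is open, it is the repelling nearby cycle for all $g\in H$ close to $\xi$.
\end{corollary}

\begin{proof}
Since $I$ is a cluster of each $\xi^t$, it is contained in a cluster of $\xi_\mu$. The first assertion follows from Lemma \ref{lem:horo}.

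Assume $I$ is open and let $g_m\to\xi$. Extracting a subsequence, we may assume that the repelling nearby cycle of $g_m$ is always the same cycle $R$, and that Proposition \ref{prop:slide} applies. The cluster $I$ is open for each $\xi^t$, and near each $\xi^t$ the repelling nearby cycle depends continuously on $g\in H$. By uniform convergence on $[0,t]$, the repelling nearby cycle of $g_m^{[t]}$ is still $R$ for large $m$. So, if $t_m\to+\infty$ slowly enough, $R$ and $C_i$ have the same limit along the sequence $g_m^{[t_m]}$. By Lemma \ref{lem:horo}, $R=R_i(\mu_i)$.
\end{proof}

\section{Recovering the multipliers\label{sec:mult}}

So far, one polynomial could be a limit of maps of $H$ for two different labelings of its cycles. We now show that the multipliers do not depend on the approach, starting with horocyclic limits.

\begin{lemma}\label{lem:kernel}
Let $\xi_\mu=(f,x_1,\ldots,x_n)$. There are a sequence $g_m\in H$ tending to $\xi_\mu$ and, for each $i$, a periodic Fatou component $V_i$ of $f$ attracted to the cycle of $x_i$, such that each compact subset of $V_i$ lies in $U_i(g_m)$ for large $m$.
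\end{lemma}

\begin{proof}
Define $g_m$ by $\lambda_i=0$ if $\mu_i=0$, and $\tau_i=m$ otherwise. In the first case, the Fatou component containing $x_i$ is suitable. In the second case, the maps $\psi_m$ of \S\ref{sec:pinch} are defined on the right half-plane. Along a subsequence, they converge to a map $\psi$ with $F\circ\psi(Z)=\psi(Z+1)$, where $F:=f^{p_ik_i}$.

Assume $\psi$ is constant. The arc $\psi_m((0,1])$ starts at $c_i$, and its image $\psi_m((1,2])$ by $g_m^{p_ik_i}$ shrinks to a point. By Lemma \ref{lem:lemniscate}, so does the arc itself. The constant is then a critical fixed point of $F$. This is impossible, because $c_i$ is attracted to a cycle whose multiplier tends to $\mu_i\neq0$.

So, the image of $\psi$ is open, and lies in a bounded Fatou component $V_i$ fixed by $F$. For $r>0$, the Cauchy estimate shows that $g_m^{p_ik_i}$ moves the points of $\psi_m([r,+\infty))$ by at most $2/r$. This arc ends at $z_i$, and by Lemma \ref{lem:lemniscate}, its diameter tends to $0$ as $r\to+\infty$, uniformly in $m$. Hence $\psi(r)\to x_i$, and $V_i$ is an immediate parabolic basin of $x_i$.

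Let $\Psi$ be a Fatou coordinate on $V_i$. Then $\Psi\circ\psi$ induces a non-constant holomorphic map of $\C/\Z$ to itself, which is onto by Picard's Theorem. Since $\Psi$ is injective on a petal, every $F$-orbit in $V_i$ enters the image of $\psi$. Let $Y\subset V_i$ be a connected compact set containing $\psi(1)$. Some iterate $F^j(Y)$ lies in the image of $\psi$. By Hurwitz's Theorem, a fixed neighborhood of $F^j(Y)\cup\{\psi(1)\}$ lies in the image of $\psi_m$ for large $m$. So, $Y$ is in the Fatou set of $g_m$ and meets $U_i(g_m)$.
\end{proof}

\begin{lemma}\label{lem:label}
If $\pi(\xi_\mu)=\pi(\xi_{\mu'})$, then $\mu=\mu'$.
\end{lemma}

\begin{proof}
Let $f$ be this polynomial. Lemma \ref{lem:kernel} provides $g_m$, $V_i$ for $\mu$, and $g'_m$, $V'_i$ for $\mu'$. The $V_i$ belong to $n$ distinct cycles of components, each of which contains a critical point. So, all critical points of $f$ are attracted to attracting or parabolic cycles, and each $V_i$ is a Jordan domain whose return map has degree $2$. The same holds for the $V'_j$. In particular, $V_i=f^l(V'_j)$ for some $j$ and $l$. We claim that $j=i$.

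The curve $\partial V_i$ contains infinitely many periodic points. Choose two repelling ones, and let $y$ be either of them. It is the landing point of a periodic external ray, and this persists for the continuation $y(g)$ when $g$ is close to $f$. Let $h$ be the contracting inverse branch at $y$ of an iterate of $f$ fixing $y$ and $V_i$. Choose $z\in V_i$ close to $y$, and a path in $V_i$, close to $y$, from $z$ to $h(z)$. For large $m$, a fixed neighborhood of this path lies in $U_i(g_m)$ and contains $h_m(z)$, where $h_m$ is the perturbed branch. Its images by the iterates of $h_m$ form a connected subset of the Fatou set accumulating at $y(g_m)$. So, $y(g_m)\in\partial U_i$. Likewise, $y(g'_m)$ is on the boundary of $(g'_m)^l(U_j)$.

Whether a given ray lands on the boundary of a given periodic component does not depend on $g\in H$. Thus, the boundaries of $U_i$ and $g^l(U_j)$ have two points in common. These components are therefore equal, and $j=i$. It follows that $\mu_i$ and $\mu'_i$ are both the derivative of $f^{p_i}$ along the cycle which attracts $V_i$.
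\end{proof}

\begin{proposition}\label{prop:same}
Assume $\pi(\xi)=\pi(\eta)$, and let $\xi^t$ and $\eta^t$ be curves given by Proposition \ref{prop:slide}. Then $\pi(\xi^t)=\pi(\eta^t)$ for all $t$, $\mu(\xi)=\mu(\eta)$ and $\lambda(\xi)=\lambda(\eta)$. Consequently, $\lambda$ extends continuously to $\Hb$.
\end{proposition}

\begin{proof}
Assume both curves project to $f$ at time $t_0$, and use the coordinates $\Phi$ near $f$. At time $t_0+t$, with $t$ small, each non-parabolic multiplier has been multiplied by ${\rm e}^{-t}$, all the $a_j$ vanish, and for each closed cycle, $T$ has increased by $(\nu+1)t$. This description does not involve the labels, so it is the same for both curves. The set of times at which the projections agree is thus open and closed.

Letting $t\to+\infty$ and using Lemma \ref{lem:label}, we get $\mu(\xi)=\mu(\eta)=:\mu$. For large $t$, both $\xi^t$ and $\eta^t$ are close to $\xi_\mu$. If $\mu_i=0$, they have the same point $z_i$, namely the continuation of a superattracting point. So ${\rm e}^{-t}\lambda_i(\xi)={\rm e}^{-t}\lambda_i(\eta)$. If $\mu_i\neq0$, then $\lambda_i(\xi)=\mu_i=\lambda_i(\eta)$. The last assertion holds since $\pi$ is a quotient map.
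\end{proof}

\section{Blowing up the polydisk\label{sec:ball}}

In this section, $v(H)\leq2$.

\subsection{The model}

A {\em link} $e$ consists of indices $i<j$ and roots of unity $\omega$, $\omega'$ such that $R_i(\omega)=R_j(\omega')$. Two distinct periodic Fatou components have at most one common boundary point, so there are finitely many links. Set
\[\Lambda_e:=\{\lambda\in\Db^n~;~\lambda_i=\omega,\ \lambda_j=\omega'\}.\]
Near $\Lambda_e$, using the coordinates \eqref{eq:taui}, set
\[s:=\tau_i+\tau_j\quad\text{and}\quad\chi_e:=\frac{\im(\tau_i-\tau_j)}{|\tau_i|+|\tau_j|}\cdot\frac1{1+s},\]
with $\chi_e=0$ when exactly one of $\tau_i$, $\tau_j$ is infinite. Multiplying by a cut-off function equal to $1$ near $\Lambda_e$, we obtain a bounded continuous function $\chi_e$ on $\Db^n\ssm\Lambda_e$. Let $K$ be the closure of the graph of $(\chi_e)_e$ over $\D^n$. It is a compactification of $\D^n\simeq H$ which projects onto $\Db^n$.

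Above a point of $\Lambda_e$, the function $\chi_e$ records the limit of $s$, which is either $\infty$ or a point of the half-plane $\re s\geq0$. In the second case, it also records the sign $\eps=\pm1$ for which $\im\tau_i\to\eps\infty$, since $\chi_e\to\eps/(1+s)$. Its values form two tangent closed disks.

\begin{lemma}\label{lem:K}
The space $K$ is a closed ball whose interior is $\D^n$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:top}, it is enough to prove that $K$ is a manifold with boundary whose interior is $\D^n$. Since $v(H)\leq2$, the links $e$ such that $\Lambda_e$ contains a given point involve disjoint pairs of indices. So, $K$ is locally a product of copies of $\Db$ and of the space $K_2$ obtained from the same construction with two variables $\tau_1,\tau_2$. Here the variables range in the closed right half-plane, with $\infty$ added and $0$ removed.

Where $\tau_1$ or $\tau_2$ is finite, $K_2$ is a product of two surfaces with boundary. Near a point where both are infinite and $s$ is finite, we use the coordinates
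\[s,\quad u:=\frac1{|\im(\tau_1-\tau_2)|}\quad\text{and}\quad w:=u\re(\tau_1-\tau_2).\]
They identify $K_2$ locally with the set $\{\re s\geq0,\ u\geq0,\ |w|\leq u\re s\}$. Rescaling $w$, we see that this set is homeomorphic to the convex set $\{|w|\leq\min(u,\re s)\}$.

There remains one point, where $\rho:=\min(|\tau_1|,|\tau_2|,|s|)$ is infinite. Positive dilations act on $K_2$, and the neighborhood $\{\rho\geq1\}$ of this point is the cone over the compact set $S:=\{\rho=1\}$. The set $S$ is the quotient of $\{0<\rho<\infty\}$ by dilations. Normalizing $|\tau_1|$, $|\tau_2|$ or $|s|$ to $1$ in the previous charts shows that $S$ is a $3$-manifold with boundary. Its interior is $\{\re\tau_1>0,\ \re\tau_2>0\}/\R_{>0}\simeq\R^3$. By Lemma \ref{lem:top}, $S$ is a closed ball. Hence the cone is a closed ball with its vertex on the boundary.
\end{proof}

\subsection{Identifying the closure}

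\begin{lemma}\label{lem:E}
The map $\lambda^{-1}:\D^n\to H$ extends continuously to a map $E:K\to X$.
\end{lemma}

\begin{proof}
Let $\kappa\in K$. By Lemma \ref{lem:K}, the set of accumulation points in $X$ of the sequences of $H$ tending to $\kappa$ is connected. Let $\xi$ be one of them. Its multipliers are given by $\kappa$. By Corollary \ref{coro:collide}, two indices in the same cluster form a link $e$ with $\lambda(\xi)\in\Lambda_e$.

Conversely, let $i,j$ form such a link. If they were in distinct clusters, these would be $\{i\}$ and $\{j\}$, since $v(H)\leq2$. A closed cluster has at least two elements, so both would be open. By Corollary \ref{coro:collide}, the cycle $R_i(\mu_i)=R_j(\mu_j)$ would tend to two distinct cycles, which is absurd.

So, the clusters of $\xi$ are determined by $\kappa$. The values $\tau_I(\xi)$ are determined too: they are $\infty$ for singletons and $s$ for pairs. By Lemma \ref{lem:unique}, $\xi$ is unique. Setting $E(\kappa):=\xi$ defines a continuous extension.
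\end{proof}

\begin{lemma}\label{lem:inj}
The map $\pi\circ E:K\to\Hb$ is injective.
\end{lemma}

\begin{proof}
Assume $\xi:=E(\kappa)$ and $\eta:=E(\kappa')$ have the same projection. By Proposition \ref{prop:same}, they have the same multipliers. Construct $\xi^t$ and $\eta^t$ from sequences $g_m\to\kappa$ and $g'_m\to\kappa'$. These curves have the same projection $f_t$ and the same limit $\xi_\mu$. Let $e$ be a link with $\lambda(\xi)\in\Lambda_e$, say with indices $1$ and $2$. We must show that $\chi_e(\kappa)=\chi_e(\kappa')$.

The set $\{1,2\}$ is an open cluster of $\xi_\mu$, so the corresponding polynomial $\Pi_g$ is cubic. For $g\in A_r(\mu)$ with $r$ large, let $w_1,w_2,w_0$ be its roots, associated with $C_1$, $C_2$ and the repelling nearby cycle $R$. As $r\to+\infty$, we have $s=T-\tau(R)\sim-\tau(R)$, and \eqref{eq:tau} gives
\[s\sim\frac1{k(w_1-w_0)(w_2-w_0)}\quad\text{and}\quad\frac{\tau_1}{\tau_2}\sim-\frac{w_2-w_0}{w_1-w_0}.\]
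Using principal square roots, set
\[\theta:=(w_1-w_0)\sqrt{ks}\,\frac{\sqrt{\tau_1}}{\sqrt{\tau_2}}.\]
Then $\theta^2\to-1$. Since $A_r(\mu)$ is connected, for large $r$ the function $\theta$ stays within distance $1/2$ of just one of the points $\pm\ii$ on $A_r(\mu)$.

Fix such an $r$, and $t>r$. If $s(\kappa)=\infty$, then $\Pi_{f_t}$ has a triple root. Otherwise, it has a double root $a=\lim w_1$ and a simple root $b=\lim w_0$, and the double root contributes $s(\kappa)+2t$ to $T(f_t)$. The same holds for $\kappa'$, so $s(\kappa)=s(\kappa')$. If this value is finite, then
\[\lim_{m\to\infty}\theta(g_m^{[t]})=\ii\,\eps(\kappa)\,(a-b)\sqrt{k\bigl(s(\kappa)+2t\bigr)},\]
and similarly for $\kappa'$. The two limits cannot be opposite, so $\eps(\kappa)=\eps(\kappa')$.
\end{proof}

The map $\pi\circ E$ is continuous and injective, and its image is a compact subset of $\Hb$ containing $H$. It is therefore a homeomorphism from the ball $K$ onto $\Hb$, sending the interior to $H$. The projection $K\to\Db^n$ is injective if and only if there is no link, that is, $v(H)=1$. This proves parts (1) and (2) of Theorem \ref{theo:main}.

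\section{Self-bumps\label{sec:bump}}

Assume finally that $v(H)\geq3$, say $R_1(\mu_1)=R_2(\mu_2)=R_3(\mu_3)=:R$. Set $\mu_i:=0$ for $i>3$, and $f:=\pi(\xi_\mu)$. By Lemma \ref{lem:horo}, the only parabolic cluster of $\xi_\mu$ is $\{1,2,3\}$, and it is open. So $\Pi_g$ has degree $4$, and $\Phi=(a_1,a_2,a_3,\lambda_4,\ldots,\lambda_n)$ is a system of coordinates near $f$.

\subsection{Six curves with three limits}

Fix a large real number $s$. Let $y\in\R^3$ be one of the six permutations of $\pm(1,1,-2)$. Consider the curve $\gamma_y$ in $H$ defined for $u\geq0$ by
\[\tau_j=\frac s3+\ii uy_j\ \text{ for }j\leq3\quad\text{and}\quad\lambda_j=0\ \text{ for }j>3.\]
If $s$ is large, all these curves stay close to $\xi_\mu$. Let $\eta_y\in X$ be an accumulation point of $\gamma_y$ as $u\to+\infty$.

\begin{lemma}\label{lem:six}
The set $\{1,2,3\}$ is a closed cluster of each $\eta_y$. If $s$ is large enough, the six polynomials $\pi(\eta_y)$ take at most three values.
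\end{lemma}

\begin{proof}
Along $\gamma_y$, the quantity $\tau(R)=T-s$ is bounded. So, the multiplier of $F$ at the points of $R$ stays away from $1$, whereas it tends to $1$ at the points of $C_1$, $C_2$ and $C_3$. Thus, $R$ does not merge with those cycles. By Corollary \ref{coro:collide}, each cluster $I\subset\{1,2,3\}$ of $\eta_y$ is closed, so $\tau_I$ has a finite limit. This requires $\sum_{j\in I}y_j=0$, that is, $I=\{1,2,3\}$.

For $g=\pi(\eta_y)$, we therefore have $\Pi_g(w)=(w-a)^3(w-b)$ with $\delta:=b-a\neq0$, where $b$ corresponds to $R$. If $k=1$, then $3a+b=0$. If $k>1$, then $b=0$ or $a=0$, according to whether $R$ has period $p$ or $pk$. In all cases, $a$ and $b$ are linear functions of $\delta$ which do not depend on $y$. Since $\Phi$ is a system of coordinates, these conditions and $\lambda_4=\cdots=\lambda_n=0$ define a holomorphic disk $\delta\mapsto f_\delta$ through $f$ containing the six polynomials.

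Let $\tau_b(\delta)$ be the value of $\tau$ at the cycle of $f_\delta$ corresponding to $b$. The parameters of the six polynomials satisfy $T(f_\delta)-\tau_b(\delta)=s$. By \eqref{eq:tau},
\[\frac1{T(f_\delta)-\tau_b(\delta)}\sim k\delta^3\quad\text{as }\delta\to0.\]
This holomorphic function takes the value $1/s$ exactly three times near $0$.
\end{proof}

\subsection{Completion of the proof}

By Lemma \ref{lem:six}, there are vectors $y\neq y'$ with $\pi(\eta_y)=\pi(\eta_{y'})=:f_*$. The map $f_*$ has $n-3$ superattracting cycles and one closed parabolic cycle, with $\nu=2$ and $T(f_*)=s$. From now on, nearby cycles refer to this parabolic cycle.

Let $W$ be a small neighborhood of $f_*$. By Lemma \ref{lem:count} and the compactness of $X$, the three nearby cycles of every $g\in H\cap W$ are attracting. We may also assume that they satisfy
\[|\tau(C)|>s+1\quad\text{and}\quad\Bigl|\sum\tau(C)-s\Bigr|<1.\]
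Then $0<\re\tau(C)<s+1$, so that $\im\tau(C)\neq0$. Consequently, on each connected subset of $H\cap W$, the labels of the three nearby cycles and the signs of the numbers $\im\tau(C)$ are constant. Every neighborhood of $f_*$ contains points of $\gamma_y$ and of $\gamma_{y'}$ for which the nearby cycles are $C_1$, $C_2$, $C_3$. The signs are those of $y$ and $y'$ respectively, and they differ. So, $H$ self-bumps at $f_*$.

Next, $H$ coincides near $f_*$ with the interior of $\Hb$ in $\Pd$. Indeed, let $M(g)$ be the largest value of $|F'|$ on the nearby cycles. It is a continuous plurisubharmonic function, and $M<1$ on $H$ near $f_*$. On a ball contained in $\Hb$, we have $M\leq1$, and the ball meets $H$. The maximum principle gives $M<1$ on the ball. Its maps then have $n$ attracting cycles, so it is contained in $H$.

If $\Hb$ were a manifold with boundary, its manifold interior would be its interior in $\Pd$, by invariance of domain. The point $f_*$ would then have arbitrarily small neighborhoods meeting $H$ in a connected set. We have just seen that it does not. Theorem \ref{theo:main} is proved.

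\appendix

\section{Classical facts\label{sec:app}}

\subsection{Polynomial dynamics}

The following may be found in \cite{DH} and \cite{M3}, together with the properties of linearizing maps and Fatou coordinates used above. Let $f\in\Pd$ have a connected Julia set.

The filled Julia set is contained in $\{|z|\leq2\}$. Every repelling periodic point is the landing point of a periodic external ray, and for close polynomials, the ray with the same angle lands at the continuation of that point. Over a hyperbolic component, Julia sets and external rays move holomorphically.

If all critical points are attracted to attracting or parabolic cycles, the Julia set is locally connected and the bounded Fatou components are Jordan domains. Two of them have at most one common boundary point. Otherwise, a Jordan curve in the union of their closures would surround points of the Julia set, contradicting the maximum principle.

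\begin{lemma}\label{lem:lemniscate}
Let $P$ be a monic polynomial of degree $D$. A connected set on which $|P|\leq\delta$ has diameter at most $2D\delta^{1/D}$.
\end{lemma}

\begin{proof}
It is covered by the $D$ closed disks of radius $\delta^{1/D}$ centered at the roots.
\end{proof}

\subsection{Recognizing balls}

\begin{lemma}\label{lem:top}
A compact topological manifold with boundary whose interior is homeomorphic to $\R^m$ is a closed ball.
\end{lemma}

\begin{proof}
The boundary has a collar, by Brown's Collaring Theorem. Comparing this collar with the complements of large balls of $\R^m$ shows that the boundary is homotopy equivalent to a sphere of dimension $m-1$. It is thus a sphere, by the topological Poincar\'e conjecture, which is known in all dimensions. A parallel copy of the boundary is a bicollared sphere in $\R^m$, and it bounds a copy of the manifold. By Brown's Generalized Schoenflies Theorem, that copy is a closed ball.
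\end{proof}

\end{document}
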